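\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bR}{\mathbf R}
\newcommand{\q}{\mathfrak q}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\RR}{\mathrm{RR}}
\newcommand{\sbar}{\overline\sigma}
\newcommand{\dbar}{\overline\partial}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\title[Curvature and the second Chern class]
{Curvature and the second Chern class of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Beckmann and Song which bounds the second
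Betti number of a hyperk\"ahler manifold by its Riemann--Roch polynomial and decides
when $c_2$ belongs to the Verbitsky component. One integration by parts takes the
place of graph homology and the Wheeling Theorem. As a complement, we show that the
positivity hypothesis of the theorem is always satisfied.
\end{abstract}
\maketitle

\section{Introduction}

Hyperk\"ahler manifolds are one of the three building blocks of compact K\"ahler
manifolds with vanishing first Chern class \cite{Beauville}. By this term we mean a
simply connected compact K\"ahler manifold $X$ such that $H^{2,0}(X)$ is spanned by a
symplectic form $\sigma$. Its dimension is denoted by $2n$.

The characteristic classes of $X$ are tied to the Beauville--Bogomolov--Fujiki form
$q_X$. By Fujiki and Huybrechts (\cite{Fujiki}, \cite[Corollary~23.17]{GHJ}), every
polynomial in the Chern classes $\gamma\in H^{4k}(X,\bR)$ has a \emph{generalized
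Fujiki constant} $C(\gamma)$, characterized by
\begin{equation}\label{eq:fujiki}
\int_X\gamma\,x^{2n-2k}=C(\gamma)\,q_X(x)^{n-k}\qquad\text{for all }x\in H^2(X,\bR).
\end{equation}
The constants of the Todd class make up the Riemann--Roch polynomial
\[
\RR_X(q)=A_0q^n+A_1q^{n-1}+\dots+A_n,\qquad A_k\coloneqq\frac{C(\td_{2k})}{(2n-2k)!}.
\]
We identify $\Sym^2H^2(X,\bR)$ with its image in $H^4(X,\bR)$, the degree four part of
the Verbitsky component. Our aim is a simpler proof of the following result.

\begin{theorem}[{Beckmann--Song \cite[Theorem~1.1]{BS}}]\label{thm:main}
Let $X$ be a hyperk\"ahler manifold of dimension $2n\ge4$.
\begin{enumerate}
\item The inequality
\begin{equation}\label{eq:hyp}
2nA_0A_2<(n-1)A_1^2
\end{equation}
is equivalent to $C(c_2^2)>2C(c_4)$, and to $C(\ch_4)>0$. It is satisfied whenever
$\RR_X$ has $n$ distinct real roots.
\item Under the assumption \eqref{eq:hyp},
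\begin{equation}\label{eq:bound}
b_2(X)\le\frac1{1-\dfrac{2nA_0A_2}{(n-1)A_1^2}}-(2n-2)
=9-2n+\frac{10\,C(c_4)}{C(c_2^2)-2C(c_4)}.
\end{equation}
\item One has $c_2\in\Sym^2H^2(X,\bR)$ exactly when \eqref{eq:hyp} holds and
\eqref{eq:bound} is an equality.
\end{enumerate}
\end{theorem}

All three assertions concern a single number $\delta$. A curvature computation
expresses $C(c_2^2)$ and $C(c_4)$ through $\delta$, and turns \eqref{eq:hyp} into
$\delta>0$. The Hodge--Riemann relations give $\delta\le1/(b_2(X)+2n-2)$, with equality
exactly when $c_2\in\Sym^2H^2(X,\bR)$. The whole proof is contained in
Section~\ref{sec:bound}. Besides \eqref{eq:fujiki}, which is needed to state the
theorem, it uses the basic properties of $q_X$ and of the Ricci-flat metric,
Chern--Weil theory, and classical Hodge theory.

Working with the curvature itself has a further benefit. In Section~\ref{sec:further},
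which plays no role in the proof of Theorem~\ref{thm:main}, we bound $\delta$ from
below and obtain the following.

\begin{theorem}\label{thm:positive}
Every hyperk\"ahler manifold of dimension $2n\ge4$ satisfies
\[
1-\frac{2nA_0A_2}{(n-1)A_1^2}\ge\frac1{(n+3)(2n+1)}.
\]
In particular $C(\ch_4)>0$, the bound \eqref{eq:bound} always holds, and
$b_2(X)\le2n^2+5n+5$.
\end{theorem}

\subsection*{Relation to other work}
The proof in \cite{BS} has two main inputs. The first is Nieper-Wi\ss kirchen's
factorization of the polynomial attached to $\td^{1/2}$ (\cite{NW}, see also
\cite{HS,BN}). It is derived in \cite{BS} from the Rozansky--Witten weight system, its
compatibility with the gluing of graphs, and the Wheeling Theorem. We prove the one
consequence that is needed, Proposition~\ref{prop:curvature}, without these tools.
The ideas behind this step do come from Rozansky--Witten theory. The identity
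\eqref{eq:jacobi} is the Jacobi identity of \cite{RW,Kapranov}, the use of $h^{0,2}=1$
is taken from \cite{HS}, and our contractions are tensor forms of the evaluations of
the graphs $\Theta^2$ and $\Theta_2$ in \cite{HS,SawonThesis}.

The second input is an application of the Hodge--Riemann relations to $c_2$, an idea
due to Guan \cite[Lemma~3]{Guan}, which we keep. Both \cite{BS} and Sawon
\cite{Sawon}, who found the bound independently in terms of Rozansky--Witten
invariants, project $c_2$ to the Verbitsky component, identify the projection by a
deformation argument, and compute Fujiki constants in an orthonormal basis. In
Proposition~\ref{prop:hodge} the classical formula for the Laplacian of a power of a
quadratic form replaces these three steps.

The positivity of $C(\ch_4)$ was conjectured in \cite{BS,Sawon} and is known for $n=2$
\cite{OSV,Sawon}. We are not aware of an earlier proof in all dimensions. Ours adapts
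Verbitsky's Lefschetz theory for hyperholomorphic bundles \cite{Verbitsky}. The
resulting numerical bound is Guan's $b_2(X)\le23$ when $n=2$. For $n\ge3$, better
numerical bounds are obtained by other methods in the preprints
\cite{FWWZ,FWZ1,FWZ2}.

\section{The bound}\label{sec:bound}

This section contains the proof of Theorem~\ref{thm:main}. We fix a Ricci-flat
K\"ahler metric $g$ on $X$, with K\"ahler class $\omega$ and curvature $F$. The form
$\sigma$ is parallel \cite{Beauville}, and we scale it so that $q_X(\sigma+\sbar)=1$.

It is convenient to renormalize the Fujiki constants. For $\gamma\in H^{4k}(X,\bR)$,
let $I(\gamma)$ be the number, if there is one, such that
\begin{equation}\label{eq:I}
\int_X\gamma\,e^x=I(\gamma)\,\frac{q_X(x)^{n-k}}{(n-k)!}
\qquad\text{for all }x\in H^2(X,\bR).
\end{equation}
For a characteristic class, $I(\gamma)=\frac{(n-k)!}{(2n-2k)!}C(\gamma)$. Taking
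$x=\omega$ shows that $I(1)>0$. It also shows that $I(c_2)>0$, because
$\int_Xc_2\,\omega^{2n-2}$ is a positive multiple of $\|F\|^2_{L^2}$ and $X$ is not
flat. We set
\[
s\coloneqq\frac{I(c_2)^2}{I(1)}>0,\qquad m\coloneqq b_2(X)+2n-2.
\]

\begin{proposition}\label{prop:hodge}
We have $I(c_2^2)\ge(1-\frac2m)s$, with equality if and only if
$c_2\in\Sym^2H^2(X,\bR)$.
\end{proposition}

\begin{proof}
Let $\q\in\Sym^2H^2(X,\bR)$ be the dual of $q_X$, a class of type $(2,2)$, and let
$\Delta$ be the corresponding Laplace operator on the vector space $H^2(X,\bR)$. Then
$\Delta e^x=\q e^x$ and $\Delta q_X^j=2j(b_2(X)+2j-2)q_X^{j-1}$. Applying $\Delta$ to
\eqref{eq:I} gives
\[
I(\q\gamma)=2(m-2k)I(\gamma)\qquad(k<n).
\]
Put $\zeta\coloneqq c_2-t\q$ with $t\coloneqq I(c_2)/(2mI(1))$. Then $I(\zeta)=0$,
hence $I(\q\zeta)=0$, and
\[
I(\zeta^2)=I(c_2^2)-tI(\q c_2)=I(c_2^2)-\left(1-\tfrac2m\right)s.
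\]

Polarizing the identity $\int_X\zeta x^{2n-2}=0$, we see that $\zeta$ pairs to zero
with every product of $2n-2$ classes of degree two. By Poincar\'e duality
$\zeta\omega^{2n-3}=0$, so $\zeta$ is a real primitive $(2,2)$-class. The
Hodge--Riemann relations give $\int_X\zeta^2\omega^{2n-4}\ge0$, that is,
$I(\zeta^2)\ge0$. Equality forces $\zeta=0$, and thus $c_2=t\q$. Conversely, if
$c_2\in\Sym^2H^2(X,\bR)$, then $\zeta\omega^{2n-4}$ is a sum of products as above, so
$I(\zeta^2)=0$.
\end{proof}

\begin{proposition}\label{prop:curvature}
There is a real number $\delta$ such that
\[
I(c_2^2)=(1-2\delta)s\qquad\text{and}\qquad12\,I(\ch_4)=5\delta s.
\]
\end{proposition}

Before the proof we fix some linear algebra. Let $z_a$ be local holomorphic
coordinates and $e_a=\partial/\partial z_a$, and define the frame $e^a$ of $T_X$ by
requiring $\sigma(e_a,e^b)$ to be the identity matrix. A lower index on a tensor means
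evaluation on $e_a$, an upper index means evaluation on $e^a$, and an index occurring
in both positions is summed. The tensor $e_a\otimes e^a$ is globally defined,
holomorphic and skew. Hence contractions commute with $\dbar$, and
\emph{exchanging the two positions of a summed index changes the sign}.

For an endomorphism $A$ of $T_X$, put $A_{cd}\coloneqq\sigma(Ae_d,e_c)$. Then
$A^c{}_d$ is the matrix of $A$, so
\begin{equation}\label{eq:matrix}
(AB)_{cd}=A_{cr}B^r{}_d,\qquad\tr A=A^c{}_c,\qquad\tr(AB)=-A_{cd}B^{dc}.
\end{equation}
The entries may be differential forms, which are multiplied in the order written.

Finally, put $\sigma_k\coloneqq\sigma^k/k!$. For tensors $t$ whose entries are forms
of even degree,
\begin{equation}\label{eq:pfaffian}
\begin{aligned}
\Big(\sum t_{ab}\,dz_adz_b\Big)\sigma_{n-1}&=t_a{}^a\,\sigma_n,\\
\Big(\sum t_{abcd}\,dz_adz_bdz_cdz_d\Big)\sigma_{n-2}
&=\big(t_a{}^a{}_b{}^b-t_{ab}{}^{ab}+t_{ab}{}^{ba}\big)\sigma_n.
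\end{aligned}
\end{equation}
Indeed, the right-hand sides are Pfaffians, so both sides depend only on the
alternating part of $t$. On an exterior monomial in a symplectic basis, both sides
give $\sigma_n$ for a product of conjugate pairs, and zero if some factor is unpaired.

\begin{proof}[Proof of Proposition~\ref{prop:curvature}]
\emph{Step 1: the square of the curvature.}
Write $\frac i{2\pi}F=\sum dz_a\wedge R_a$, where the $R_a$ are $\dbar$-closed
$(0,1)$-forms with values in endomorphisms of $T_X$. The tensor
$R_{abc}\coloneqq(R_a)_{bc}$ is symmetric in $a,c$ since $g$ is K\"ahler, and in $b,c$
since $\sigma$ is parallel. Define
\[
P_{abcd}\coloneqq R_{abr}R_{cd}{}^r,\qquad\text{so that}\qquad
(R_aR_b)_{cd}=P_{acbd}.
\]
This is a $\dbar$-closed $(0,2)$-form with values in $\Omega_X^{\otimes4}$. It is
symmetric in $a,b$ and in $c,d$. Moreover $P_{abcd}=P_{cdab}$, as the sign from
commuting two $1$-forms cancels the sign from moving $r$.

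View $R$ as a $(0,1)$-form with values in $\Omega_X^{\otimes3}$. Since $\dbar R=0$,
the curvature of this bundle applied to $R$ equals $\dbar\nabla^{1,0}R$. Now $R_a$
acts on the first slot of $R_{bcd}$ by $-R_{ab}{}^rR_{rcd}=P_{abcd}$, and likewise on
the other two slots. Comparing the coefficients of $dz_a$, we get
\begin{equation}\label{eq:jacobi}
P_{abcd}+P_{acbd}+P_{adbc}=\dbar\eta_{abcd},
\end{equation}
where the global tensor $\eta$ is defined by
$-\frac i{2\pi}(\nabla^{1,0}R)_{bcd}=\sum dz_a\wedge\eta_{abcd}$.

\smallskip
\emph{Step 2: contractions.} Put
\[
\kappa_{ab}\coloneqq\tr(R_aR_b),\quad K\coloneqq R_aR^a,\quad
\theta\coloneqq\tr K,\quad N\coloneqq\tr K^2,\quad M\coloneqq\tr(R_aR_bR^aR^b).
\]
The tensor $\kappa_{ab}=P_a{}^c{}_{bc}$ is skew because the $R_a$ have odd degree, and
$\kappa_a{}^a=\theta$. The symmetries of $P$ give
$K_{cd}=P_{ac}{}^a{}_d=-\kappa_{cd}$. Also $\tr(R_aKR^a)=-\tr(R^aR_aK)=N$. By
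\eqref{eq:matrix} we therefore have
\begin{equation}\label{eq:N}
N=\kappa_{ab}\kappa^{ab}=\tr(R_aR_bR^bR^a)=-P_{acbd}P^{acbd}.
\end{equation}
In the same way $M=-P_{acbd}P^{adbc}$, and exchanging the names of $b$ and $d$ gives
$M=-P_{acbd}P^{abcd}$. Adding the three expressions and using \eqref{eq:jacobi}, we
obtain
\begin{equation}\label{eq:exact}
N+2M=-\dbar\big(P_{acbd}\,\eta^{abcd}\big).
\end{equation}

\smallskip
\emph{Step 3: integration.}
For a $(0,2k)$-form $\varphi$ let
$[\varphi]\coloneqq\int_X\varphi\,\sigma_n\sbar^{n-k}$. By Stokes' theorem this
vanishes if $\varphi$ is $\dbar$-exact. For a characteristic class $\gamma$ of degree
$4k$, taking $x=\sigma+\sbar$ in \eqref{eq:I} gives
$I(\gamma)=\int_X\gamma\,\sigma_{n-k}\sbar^{n-k}$. By Chern--Weil theory, the classes
$2c_2=-2\,\ch_2$ and $24\,\ch_4$ are represented by
\[
\sum\kappa_{ab}\,dz_adz_b\qquad\text{and}\qquad
\sum\tr(R_aR_bR_cR_d)\,dz_adz_bdz_cdz_d.
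\]
Hence \eqref{eq:pfaffian} and \eqref{eq:N} yield
\[
I(1)=[1],\quad2I(c_2)=[\theta],\quad4I(c_2^2)=[\theta^2]-2[N],\quad
24I(\ch_4)=2[N]-[M].
\]
As $h^{0,2}(X)=1$, the form $\theta$ is $\dbar$-cohomologous to a constant multiple of
$\sbar$, so $[\theta^2]=[\theta]^2/[1]=4s$. By \eqref{eq:exact}, $[M]=-\frac12[N]$.
Both formulas follow with $\delta\coloneqq[N]/[\theta^2]$, and they show that $\delta$
is real.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Recall that $12\,\ch_4=c_2^2-2c_4$, $12\td_2=c_2$ and $720\td_4=3c_2^2-c_4$.
Proposition~\ref{prop:curvature} therefore gives
\[
I(c_2^2-2c_4)=5\delta s,\qquad I(c_4)=\tfrac12(1-7\delta)s,\qquad
I(\td_4)=\tfrac1{288}(1-\delta)s.
\]
Since $A_k=I(\td_{2k})/(n-k)!$, it follows that
\begin{equation}\label{eq:delta}
\frac{2nA_0A_2}{(n-1)A_1^2}=\frac{2I(1)I(\td_4)}{I(\td_2)^2}=1-\delta.
\end{equation}
Thus each of the three inequalities in (1) says that $\delta>0$. If
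$\lambda_1,\dots,\lambda_n$ are the roots of $\RR_X$, then \eqref{eq:delta} reads
\[
\delta=\frac{\sum_{i<j}(\lambda_i-\lambda_j)^2}{(n-1)\big(\sum_i\lambda_i\big)^2},
\]
which is positive when the roots are real and distinct. This proves (1).

Comparing the two propositions, we find that $\delta\le1/m$, with equality if and only
if $c_2\in\Sym^2H^2(X,\bR)$. When $\delta>0$, this inequality becomes
\[
b_2(X)+2n-2\le\frac1\delta=7+\frac{10\,C(c_4)}{C(c_2^2)-2C(c_4)},
\]
which is (2). Finally, $\delta=1/m$ holds exactly when $\delta>0$ and $m=1/\delta$.
This is (3).
\end{proof}

\begin{example}\label{ex:known}
For $\mathrm{K3}^{[n]}$-type the roots of $\RR_X$ are $-4,-6,\dots,-2n-2$, so
$\delta=\frac{n+1}{3(n+3)^2}$. For $\mathrm{Kum}_n$-type they are $-2,-4,\dots,-2n$,
so $\delta=\frac1{3(n+1)}$. When $n=2$ these values are $\frac1{25}$ and $\frac19$,
and they equal $1/m$ for $b_2=23$ and $b_2=7$, as observed in \cite{BS}.
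\end{example}

\section{Further consequences}\label{sec:further}

We now prove Theorem~\ref{thm:positive}. In Proposition~\ref{prop:hodge} we applied
the Hodge--Riemann relations to $c_2$, which is a contraction of $P$. Here we apply a
similar argument to $P$ itself.

We keep the notation of Section~\ref{sec:bound} and write
$\langle t,u\rangle\coloneqq t_{abcd}u^{abcd}$. Let $E\subset\Omega_X^{\otimes4}$ be
the parallel subbundle of tensors for which the contraction of any two slots vanishes.
The holonomy group of $g$ is $\mathrm{Sp}(n)$ \cite{Beauville}. So, after rescaling
$g$, there is a parallel orthogonal complex structure $J$, anticommuting with the
given one, such that $\sigma(u,v)=g(Ju,v)$ on $T_X$. We call a complex covariant
tensor $t$ \emph{$J$-real} if $J^*t=\overline t$. For instance, $\sigma$ is $J$-real.

\begin{lemma}\label{lem:index}
Let $W$ be a $J$-real, $\dbar$-closed $(0,2)$-form with values in $E$. Then
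$[\langle W,W\rangle]\le0$.
\end{lemma}

\begin{proof}
The $\mathrm{Sp}(n)$-invariant tensors with four slots are spanned by the three
products of two copies of $\sigma$, and $E$ is orthogonal to these. Hence $E$ has no
nonzero parallel section and, by the Bochner principle, no nonzero holomorphic
section. The Laplacian $\square=\dbar\dbar^*+\dbar^*\dbar$ is therefore bijective on
smooth sections of $E$.

We now use a unitary frame $e_a$ at a point. Let $\iota_a$ be the contraction with
$\overline e_a$ and let $\varepsilon_a$ be its adjoint. We have
$\dbar=\sum\varepsilon_a\nabla_{\overline e_a}$ and
$\dbar^*=-\sum\iota_a\nabla_{e_a}$. As $\sbar$ is parallel, every section $f$ of $E$
satisfies
\[
\square(f\sbar)=(\square f)\sbar
+\sum_{a,b}F(e_a,\overline e_b)f\otimes\varepsilon_b\iota_a\sbar.
\]
The last sum vanishes. Indeed, fix a matrix entry $(c,d)$ of the curvature. By the
pair symmetry of the Riemann tensor, the operator
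$\sum_{a,b}g(F(e_a,\overline e_b)e_c,\overline e_d)\,\varepsilon_b\iota_a$ is the
action of $F(e_c,\overline e_d)$ on $(0,2)$-forms, and this action kills $\sbar$. It
follows that every form $f\sbar$ lies in the image of $\square$. The harmonic part $h$
of $W$ is thus pointwise orthogonal to $E\otimes\sbar$. In other words, the
contraction of its two form indices with respect to $\sbar$ is zero.

In a unitary frame we have $e^a=J\overline e_a$. So $J$-reality says that raising all
six indices of $W$, the two form indices included, conjugates its components. The
complex conjugate of the second formula in \eqref{eq:pfaffian} now gives
$\langle h,W\rangle\,\sbar_{n-2}=-(h,W)\,\sbar_n$, where $(\,,)$ is the pointwise
Hermitian product. Since $W-h$ is $\dbar$-exact, we conclude that
\[
[\langle W,W\rangle]=[\langle h,W\rangle]=-c\,(h,W)_{L^2}=-c\,\|h\|^2_{L^2}
\]
for some constant $c>0$.
\end{proof}

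\begin{proof}[Proof of Theorem~\ref{thm:positive}]
We remove the traces of $P$, as in the definition of the Weyl tensor. Put
\[
\beta_{ab}\coloneqq\frac1{2n+2}\Big(\kappa_{ab}-\frac{\theta\,\sigma_{ab}}{4n+2}\Big),
\qquad
B_{abcd}\coloneqq\sigma_{ac}\beta_{bd}+\sigma_{ad}\beta_{bc}
+\sigma_{bc}\beta_{ad}+\sigma_{bd}\beta_{ac},
\]
and $W\coloneqq P+B$. Since $\beta_b{}^b=\theta/(4n+2)$, we have
\[
B_{abc}{}^b=(2n+2)\beta_{ac}+\beta_b{}^b\sigma_{ac}=\kappa_{ac}=-P_{abc}{}^b.
\]
As $W$ is symmetric in $a,b$ and in $c,d$, all its contractions vanish. So $W$ is a
$\dbar$-closed $(0,2)$-form with values in $E$.

The Riemann tensor is real and $J$-invariant, and $\sigma$ is $J$-real. Because of the
factor $\frac i{2\pi}$, this gives $J^*R=-\overline R$. The tensor $W$ is built from
$R$ and $\sigma$ with real coefficients and is quadratic in $R$, so it is $J$-real.

Each term of $B$ contains a factor $\sigma$, so $\langle B,W\rangle=0$. Using
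\eqref{eq:N}, we find
\[
\langle W,W\rangle=\langle P,P\rangle+\langle B,P\rangle
=-N-4\beta_{ac}\kappa^{ac}
=\frac1{n+1}\Big(\frac{\theta^2}{2n+1}-(n+3)N\Big).
\]
Since $[\theta^2]=4s>0$ and $[N]=\delta[\theta^2]$, Lemma~\ref{lem:index} gives
$\delta\ge\frac1{(n+3)(2n+1)}$. By \eqref{eq:delta} this is the asserted inequality,
and the remaining statements follow from Theorem~\ref{thm:main}.
\end{proof}

By Example~\ref{ex:known}, the inequality of Theorem~\ref{thm:positive} is an equality
for $\mathrm{K3}^{[2]}$-type.

\end{document}
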